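\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb C}\newcommand\QQ{\mathbb Q}\newcommand\PP{\mathbb P}
\newcommand\LL{\mathbb L}\newcommand\FF{\mathbb F}
\newcommand\cC{\mathcal C}\newcommand\cF{\mathcal F}\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}\newcommand\cL{\mathcal L}\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}\newcommand\cQ{\mathcal Q}\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}\newcommand\cZ{\mathcal Z}
\newcommand\fn{\mathfrak n}\newcommand\fy{\mathfrak y}
\newcommand\bB{\mathbf B}\newcommand\tB{\widetilde{\mathbf B}}
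\newcommand\tX{\widetilde X}\newcommand\oK{\overline K}
\newcommand\rD{\mathrm D}\newcommand\CH{\mathrm{CH}}\newcommand\DM{\mathrm{DM}}
\newcommand\Bun{\mathrm{Bun}}\newcommand\Pic{\mathrm{Pic}}\newcommand\GL{\mathrm{GL}}
\newcommand\Hk{\mathrm{Hk}}\newcommand\Av{\mathrm{Av}}\newcommand\Hom{\mathrm{Hom}}
\newcommand\Tr{\mathrm{Tr}}\newcommand\id{\mathrm{id}}\newcommand\Sym{\mathrm{Sym}}

\title{Kimura's conjecture for K3 surfaces and elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex projective K3 surface has a finite-dimensional Chow motive. The same holds for every smooth projective complex surface which is not of general type. The main step is a motivic form of non-solvable base change for the Hecke eigensheaf of the Legendre family.

As consequences, Bloch's conjecture holds up to nilpotents for all self-correspondences of a K3 surface, and a correspondence between K3 surfaces which is nonzero on the $2$-form is bijective on zero-cycles of degree zero. We also obtain Kimura's conjecture for all Bridgeland moduli spaces on twisted K3 surfaces.
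\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kimura's conjecture for K3 surfaces}
A rational Chow motive is \emph{finite-dimensional} if it is the sum of a motive killed by an exterior power and a motive killed by a symmetric power. By Kimura's nilpotence theorem \cite{Ki}, every homologically trivial endomorphism of such a motive is nilpotent.

\begin{conjecture}[Kimura, O'Sullivan]\label{conj}
The motive $h(X)$ of a smooth projective variety $X$ is finite-dimensional.
\end{conjecture}

For complex surfaces, the earlier results include the following.
\begin{itemize}
\item (Kimura \cite{Ki}) The conjecture holds for surfaces dominated by a product of curves.
\item (Guletskii--Pedrini \cite{GP}) When $p_g=0$, it is equivalent to Bloch's conjecture, a proof of which is announced in \cite{OAI}.
\item (Pedrini \cite{Pe}, Bolognesi--Laterveer \cite{BL}, Floccari--Fu \cite{FF}) It holds for K3 surfaces of Picard number at least $19$, and for certain special families of K3 surfaces.
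\end{itemize}
Our main result has no condition on the Picard number, the degree or the geometric genus.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds for every smooth projective complex surface which is not of general type. In particular, it holds for all projective K3 surfaces and all elliptic surfaces.
\end{theorem}

\subsection{Bloch's conjecture for correspondences}
Bloch's conjecture predicts that the action of a correspondence on zero-cycles of a K3 surface is governed by its action on the $2$-form. Li, Yu and Zhang \cite{LYZ} proved this for (anti-)symplectic autoequivalences in Picard number at least $3$. Chen and Li \cite{CL} extended it to many surfaces of smaller Picard number, and to all (anti-)symplectic automorphisms. Both papers factor an isometry of the Mukai lattice into simple ones. Theorem \ref{thm:main} applies to arbitrary correspondences.

\begin{theorem}\label{thm:bloch}
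Let $X,X'$ be projective K3 surfaces and let $\Gamma\in\CH^2(X\times X')_\QQ$.
\begin{enumerate}
\item If $\Gamma$ is nonzero on $H^{2,0}$, then $\Gamma_*:\CH_0(X)_{\hom}\to\CH_0(X')_{\hom}$ is bijective. This applies to every dominant rational map $X\dashrightarrow X'$.
\item If $X=X'$, $m\in\QQ[x]$ and $m(\Gamma_*)$ kills $H^{2,0}(X)$, then $m(\Gamma_*)$ is nilpotent on $\CH_0(X)_{\hom}$.
\end{enumerate}
\end{theorem}

Bloch's conjecture predicts vanishing in (2); we obtain only nilpotence.

\subsection{Hyper-K\"ahler varieties}
Together with results of B\"ulles \cite{Bu}, Yin \cite{Yin} and \cite{LYZ}, Theorem \ref{thm:main} gives

\begin{theorem}\label{thm:HK}
\begin{enumerate}
\item Conjecture \ref{conj} holds for every smooth projective Bridgeland moduli space on a twisted K3 surface.
\item For every projective K3 surface $X$, the subring of $\CH^*(X^n)_\QQ$ generated by divisors and diagonals injects into cohomology.
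\item A symplectic birational automorphism of finite order of a projective variety of $K3^{[n]}$-type acts trivially on $\CH_0$.
\end{enumerate}
\end{theorem}

Part (3) includes the involutions with coinvariant lattice $E_8(-2)$, which were left open in \cite{LYZ}.

\subsection{The method}
Theorem \ref{thm:main} will be deduced from the following case.

\begin{theorem}\label{thm:key}
Let $s_0\in\CC\setminus\{0,1\}$, and let $t:C\to\PP^1$ be a connected Galois cover unramified over $0,1,\infty,s_0$. Let $E\to C$ be the minimal model of
\begin{equation}\label{eq:E}
y^2=(t-s_0)\,x(x-1)(x-t),
\end{equation}
and let $h(E)^-$ be the part of $h(E)$ on which $[-1]$ acts by $-1$. Then $\bigwedge^{b+1}h(E)^-=0$, where $b=4g_C-4+5\deg t$.
\end{theorem}

Suppose that the Hecke eigensheaf of $E$ were a motive, with an algebraic eigen-isomorphism. Then Theorem \ref{thm:key} would follow from the vanishing of an averaging functor of the kind studied in \cite{FGV}. The construction of Drinfeld and Laumon \cite{Dr,Lau} only gives a tower of motives $X_N$, in which the Hecke functor leads from $X_N$ to $X_{N+1}$.

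We construct an object $K$ lying between two terms of this tower, on which the Hecke functors of the quotients of $C$ by solvable subgroups all agree. This uses only identities in Grothendieck rings, coming from the Rankin--Selberg method and from cyclic base change. Induction from solvable subgroups then moves a functional equation down to $\PP^1$. There the relevant cohomology group is a line, and this identifies the Hecke eigenvalue with the motive of $E$.

Several ideas come from earlier work. Getz \cite{Ge} proposed to approach non-solvable base change by isolating Galois-invariant forms through Rankin--Selberg poles. Descending functional equations by induction goes back to Artin and Brauer. Motivic functions on moduli of bundles appear in \cite{Ko,HK}, and the operators $\cQ$ below imitate those of \cite{LV}.

\subsection*{Organization of the paper}
Section \ref{sec:fun} proves the identities in Grothendieck rings. Section \ref{sec:hecke} constructs the $X_N$. Section \ref{sec:iso} turns the identities into isomorphisms. Theorem \ref{thm:key} is proved in Section \ref{sec:key}, and the other theorems in Section \ref{sec:end}.

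\section{Motivic automorphic functions}\label{sec:fun}

\subsection{Notation and conventions}
We write $\DM(Y)$ for constructible motives with coefficients in $\overline\QQ$ \cite{CD}, extended to stacks as in \cite{Kh}. Realizations are $\ell$-adic. Put $\{n\}=(n)[2n]$ and $\LL=[\mathbf 1\{-1\}]$.

Let $R(Y)$ be $K_0(\DM(Y))_\QQ$ with the classes of connected complex algebraic groups inverted. A \emph{function} on a stack is a compatible family of elements of $R(Y)$, for the varieties $Y$ over it. By continuity and localization, a function is determined by its values at field-valued points. We argue with such points, so all statements in this section allow parameters.

Integration is direct image with compact support. It extends to stacks of finite type with affine stabilizers by $\int_{[Y/\GL_n]}=[\GL_n]^{-1}\int_Y$. An additive character $\psi$, satisfying Fourier inversion, is adjoined by embedding $R(Y)$ into the convolution ring $R(Y\times\mathbb A^1)$ modulo constants. We denote by $\chi$ the quadratic Kummer motive, with $\chi(0)=0$. Chebotarev's theorem gives a transfer principle:
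\begin{itemize}
\item[(T)] Two Artin--Tate classes over a field are equal if, after spreading out, they have the same Frobenius traces over finite fields.
\end{itemize}
In particular, the usual relations in spherical and Iwahori--Hecke algebras hold for our functions.

\subsection{Fourier coefficients}
Let $C$ be a smooth projective curve, $S\subset C$ a nonempty finite set and $U=C\setminus S$. Let $\Bun_S$ and $\Pic_S$ classify bundles of rank two and one trivialized along $S$. For an effective divisor $D$ on $U$, put
\[T_Df(\cF)=\int_{\cG\subset\cF,\ \det\cG=\det\cF(-D)}f(\cG),\qquad Z_Df(\cF)=f(\cF(-D)).\]
More generally, take an iterated correspondence $\int_YT_{x_1}\cdots T_{x_n}Z_L$ over a variety $Y\to U^n\times\Pic_S$. Take its invariants under a finite group acting on $Y$ and permuting the $x_i$, using the Springer action \cite{Lau}. Linear combinations of the resulting operators are called \emph{spherical}. They commute, and include $T_D$ and $Z_D$.

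For $x\in S$, let $U_x$ be the Atkin operator given by the double coset of $\mathrm{diag}(\varpi_x,1)$. A \emph{Hecke correspondence} is a composite of spherical operators, operators $U_x$ and changes of trivialization.

For $A,B\in\Pic_S$, a class $\xi\in H^1(AB^{-1}(-S))$ defines an extension $\cF_\xi$ of $B$ by $A$ split along $S$, hence a point of $\Bun_S$. For $s:A\to B\otimes\omega_C(S)$, let $\hat f(A,B,s)$ be the average of $f(\cF_\xi)\psi(\langle s,\xi\rangle)$. Sorting the subsheaves $\cG$ by $\cG\cap A=A(-D_1)$ gives
\begin{equation}\label{eq:fourier}
\widehat{T_Df}(A,B,s)=\int_{D_1+D_2=D,\ s|_{D_2}=0}\LL^{\deg D_1}\hat f(A(-D_1),B(-D_2),s).
\end{equation}
Likewise $\widehat{U_xf}(A,B,s)=\LL\hat f(A(-x),B,s)$.

Put $W(f)=\hat f(\omega_C(S),\cO,\id)$, where $\omega_C(S)$ is trivialized along $S$ by residues. Call $f$ \emph{cuspidal} if $\widehat{hf}(A,B,0)=0$ for all $A,B$ and all Hecke correspondences $h$. A very unstable bundle is an extension with $H^1(AB^{-1}(-S))=0$. Hence cuspidal functions vanish outside a set, depending only on $(C,S)$, which is bounded in each degree. The formulas above express every coefficient with $s\ne0$ in the form $W(hf)$. So a cuspidal $f$ with $W(hf)=0$ for all $h$ is zero.

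To produce cuspidal functions, take $m\gg0$ and generic points $x_1,\dots,x_m,y_1,\dots,y_m$ subject to $\sum x_i=\sum y_i$ in $\Pic_S$. Any two of them are algebraically independent. Write formally $T_x=\alpha_x+\beta_x$ and $\LL Z_x=\alpha_x\beta_x$, and put
\[\cQ^{1/2}=\prod_\iota\iota\Big(\prod_i\alpha_{x_i}-\prod_i\alpha_{y_i}\Big),\qquad \cQ=(\cQ^{1/2})^2.\]
Here $\iota$ runs over the $2^{2m}$ ways of exchanging $\alpha$'s with $\beta$'s. By \eqref{eq:fourier}, on constant terms we may take for $\alpha_x$ the translation $B\mapsto B(-x)$. So $\cQ^{1/2}$ has cuspidal image. The symbols $\cQ_0,\cQ_1,\cQ_2$ will denote such operators built from independent generic choices.

\subsection{The Rankin--Selberg series}
On functions of two variables, define
\[\Pi(u)=\sum_N\Pi_Nu^N=\int_{D,D'}\LL^{2\deg D'}\,(Z_{D'}T_D\otimes Z_{D'}T_D)\,u^{\deg(D+2D')},\]
and $\Pi_N^+=\Pi_{N+1}+\LL^2\Pi_N$. By (T) and Cauchy's identity, $\Pi_N$ is the $N$-th symmetric power of the correspondence $\int_UT_x\otimes T_x$.

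\begin{proposition}\label{prop:RS}
There is $N_1=N_1(C,S)$ with the following property. Let $N\ge N_1$, and let $F$ be cuspidal, with central character of finite order, in each variable.
\begin{enumerate}
\item We have $\Pi_{N+2}F=\LL^4\Pi_NF$.
\item Suppose that the central characters are trivial, and that $\int_{\deg\cF\in\{0,1\}}((h\otimes h')F)(\cF,\cF)=0$ for all Hecke correspondences $h,h'$. Then $\Pi_N^+F=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varepsilon$ be the product of the central characters. We use $\psi^{-1}$ for the second variable. Let $\Phi(\cF)$ be the average over $\beta\in\cO_S$ of $\psi(\sum\beta_x)F(\cF^\beta,\cF)$, where $\beta$ acts by the unipotent change of trivialization. Put $n=\deg A^{-1}B\omega_C(S)$. The stack of extensions of $B$ by $A$ split along $S$ has volume $\LL^{n+1-g_C}$. By Parseval's formula and \eqref{eq:fourier}, the integral of $\Phi$ over it is
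\[\LL^{1-g_C-n}\,\varepsilon(B)\int_{s|_S=1}W\big((T_{\mathrm{div}\,s}\otimes T_{\mathrm{div}\,s})F\big).\]
Multiply by $\varepsilon(B)^{-1}$ and integrate over $A$ and $B$. Now allow also the non-saturated subsheaves $A(-D')\subset\cF$, which account for the integral over $D'$ in $\Pi$. For $N=d-2a+2g_C-2+|S|$ we get
\[[\Pic_S^0]\,\LL^{1-g_C-N}W(\Pi_NF)=\int_{\cF\in\Bun_S^d}\frac{\Phi(\cF)}{\varepsilon(\det\cF)}\int_{A\in\Pic_S^a}\varepsilon(A)\,[\{A\to\cF:1\mapsto e_1\text{ on }S\}].\]
Since $\Phi$ has bounded support, the last class is $\LL^{N+\mathrm{const}}$ for $N\ge N_1$. So $\LL^{-2N}W(\Pi_NF)$ is a constant multiple of $\int_{\Bun_S^d}\Phi/\varepsilon(\det)$, and it depends only on the parity of $N$. Apply this to all $(h\otimes h')F$, and use that $\Pi_N$ commutes with $h\otimes h'$. Both assertions follow.
\end{proof}

\subsection{Newforms}
Let $\fn,\fy\subset S$ be disjoint, with $|\fn|\ge2$. A function \emph{has level $(\fn,\fy)$} if it has trivial central character, is invariant under the Borel subgroup at $\fn$, transforms by $\chi\circ\det$ at $\fy$, and is $\GL_2$-invariant at the rest of $S$. It thus depends on a line $\ell_c\subset\cF_c$ for each $c\in\fn$.

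Let $e_c$ be the average over $\ell_c$ and let $w_c$ be the Atkin--Lehner involution. The element $\partial_c=(e_c-w_ce_cw_c)^2$ is central and self-adjoint, and
\begin{equation}\label{eq:partial}
\partial_ce_c=\big(1-T_c^2/(1+\LL)^2\big)e_c.
\end{equation}
A function is \emph{new} if it is killed by all $e_c$ and $e_cw_c$. Let $\cL(u)$, $\cL_N$, $\cL_N^+$ be obtained from $\Pi(u)$, $\Pi_N$, $\Pi_N^+$ by composing the two tensor factors.

\begin{lemma}\label{lem:new}
Let $N\gg0$, and let $F$ be cuspidal of level $(\fn,\fy)$ in both variables.
\begin{enumerate}
\item If $z$ is spherical or $z=\partial_c$, then $(z\otimes1)\Pi_N^+F=(1\otimes z)\Pi_N^+F$.
\item If $F$ is new in both variables, then exchanging the variables of $F$ does not change $\Pi_N^+F$.
\item There is an operator $\cN=\prod_{c\in\fn}(\cL_N^+-\partial_cR_c)$, with $R_c$ a polynomial in $\partial_c$ and the $\cL_n$, such that $\cN\cQ$ has new image.
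\end{enumerate}
\end{lemma}

\begin{proof}
In Proposition \ref{prop:RS}(2) we can move $h'$ to the first variable and then average on both sides over the level group. So we may assume that $h'=1$ and that $h$ lies in the Hecke algebra of our level. The operators $z$ are central and self-adjoint in this algebra, which gives (1). On new functions the algebra acts through the $w_c$ and spherical Hecke algebras. These are commutative and self-adjoint, which gives (2).

For (3), on the image of $e_c$ we have $\cL(u)=P_c(u)\cL'(u)$. Here $\cL'$ is the series for $S\setminus\{c\}$, and by \eqref{eq:partial} the Euler factor is
\[P_c(u)=(1-\LL u)^2\big((1-u)(1-\LL^2u)+(1+\LL)^2\partial_cu\big).\]
Define $\cL'=\cL/P_c$ on all functions of our level. Apply Proposition \ref{prop:RS}(1), for $S\setminus\{c\}$, to the kernel of $\cQ^{1/2}\otimes\cQ^{1/2}$, and compose the factors. This gives $\cL'^+_{n+1}=\LL^2\cL'^+_n$ on the image of $\cQ e_c$ for large $n$. Hence the central operator $\cL_N^+-P_c(\LL^{-2})\cL'^+_N$ kills $\cQ e_c$. Finally, $P_c(\LL^{-2})$ is a multiple of $\partial_c$.
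\end{proof}

\subsection{Cyclic base change}
Let $\phi:C\to C_0$ be cyclic of prime degree $p$, with group generated by $\sigma$. Suppose that $S,\fn,\fy$ are the preimages of $S_0,\fn_0,\fy_0$, and that the ramification set $R$ lies in $S\setminus(\fn\cup\fy)$. Let $\Pi^\phi(u)$ and $\Pi^\sigma(u)$ be the series of symmetric powers of $\int_UT_x\otimes T_{\phi(x)}$ and of $\int_UT_xT_{\sigma x}$. Put $\partial_R=\prod_{x\in R}\partial_x$.

\begin{proposition}\label{prop:BC}
Fix $N\gg0$. On functions of level $(\fn,\fy)\times(\fn_0,\fy_0)$, the series
\[(1-\LL^4u^2)^p\,\Pi^\phi(u)\,\big(\cQ_1\cQ_2\,\cN^2\partial_R\,\Pi_N^{\sigma,+}\otimes\cQ_0\big)\]
is a polynomial in $u$.
\end{proposition}

\begin{proof}
Fix $c\in\fn$ and put $\theta=w_c\sigma$. For spherical $h$, let $\Tr(\theta h)$ be the trace on functions of level $(\fn\cup R,\fy)$, that is, the integral of the kernel over the diagonal. Let $\phi_*h$ be the spherical operator on $C_0$ obtained by replacing $T_x,Z_x$ by $T_{\phi(x)},Z_{\phi(x)}$. Over finite fields this is the base change homomorphism.

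Let $I$ denote an Iwahori subgroup. Let $\varphi$ be the operator on $C_0$ which averages over twists by norms of line bundles and has the following local factors:
\begin{itemize}
\item $1_{wI}$ at $\phi(c)$, and $1_I$ at the other points of $\fn_0$;
\item at a branch point, $1_I$ times the number of $p$-th roots of the image in the residual torus;
\item $\chi(\det)1_{\GL_2(\cO)}$ at $\fy_0$, and $1_{\GL_2(\cO)}$ at the rest of $S_0$.
\end{itemize}

\smallskip\noindent\textbf{Claim.} Up to a normalizing constant, $\Tr(\theta h)=\Tr(\varphi\,\phi_*h)$.
\smallskip

The left side is an integral over pairs $(\cF,\delta:\sigma^*\cF\dashrightarrow\cF)$, and the right side over pairs $(\cF_0,\gamma:\cF_0\dashrightarrow\cF_0)$. We compare them over one field-valued point of the parameter space. Such a point consists of the divisors and line bundles entering $h$ and the central average, together with the characteristic polynomial of $\gamma$, respectively of $\mathrm{Nm}\,\delta$. Because of $w_c$, the spectral curve is a geometrically integral double cover of $C_0$, ramified at $\phi(c)$. In particular the integrals are over stacks of finite type.

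A generalized Jacobian $\mathcal J$ of the normalized spectral curve, with large modulus, acts on both stacks. Over an algebraic closure there is a single (twisted) conjugacy class, by Tsen's theorem and Hilbert 90. So each quotient by $\mathcal J$ is a finite union of products of quotients of spaces of lattices by local tori. These are stratified by mixed Tate pieces. Indeed, a maximal torus is transitive on the vertices of the tree at a given distance from its fixed point or apartment, and the fibres of convolution are paved by affine spaces and tori. A torsor under a connected commutative group has the same rational motive as the group. Hence both integrals are $[\mathcal J]$ times an Artin--Tate class.

By (T) it now suffices to compare elliptic terms over a finite field containing $\mu_p$. The twisted centralizer of $\delta$ is the centralizer of $\gamma$, and Hasse's norm theorem applies. So we only have to match local orbital integrals. Outside $S_0$ this is the fundamental lemma for base change: a spherical function and its image under $\phi_*$ have matching twisted and ordinary orbital integrals \cite{La,HL}. At the unramified points of $S_0$, which are split, matching is convolution.

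Consider a branch point, with local fields $F/F_0$. If $\delta\sigma$ fixes a point of $\GL_2(F)/I$, then the residual eigenvalues of $\gamma$ are nonzero $p$-th powers. Otherwise said, both sides vanish unless this holds. When it holds, Hensel's lemma lets us take $\delta\in\cO_{F_0}[\gamma]$ with $\delta^p=\gamma$. A point is then fixed by $\delta\sigma$ if and only if it is fixed by both $\gamma$ and $\sigma$. The fixed set of $\sigma$ consists of $|H^1(\langle\sigma\rangle,I)|=p^2$ copies of $\GL_2(F_0)/I$. This proves the Claim.

\smallskip
Now consider the partial trace
\[\Xi(h)=(\Tr\otimes\id)\big((\theta h\cQ_1\otimes\cQ_2)\Pi_N^+\big).\]
Take $h=\Pi^\phi(u)(1\otimes\cQ_0)$, where the second factor of $h$ acts on a third variable, on $C_0$. Then $\phi_*\Pi^\phi(u)$ is the product of the $p$ twists of the series $\Pi(u)$ of $C_0$ by the characters of $\langle\sigma\rangle$. Each twist is conjugate to $\Pi(u)$ by a character of the determinant. The kernel of $\varphi\,\phi_*\cQ_1$ is a sum of cuspidal functions with central characters of finite order. By the Claim and Proposition \ref{prop:RS}(1), $(1-\LL^4u^2)^p\,\Xi(h)$ is a polynomial. On the other hand, $\Xi(h)=h\,\Xi(1)$ by Lemma \ref{lem:new}(1).

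It remains to compute $\Xi(1)\cN^2\partial_Re_R$, where $e_R=\prod_{x\in R}e_x$. By Lemma \ref{lem:new}(1) we may move $\cN\partial_R$ under the trace. For $x\in R$ put $v=(1-e_x)w_xe_x$ and $v'=e_xw_x(1-e_x)$. These commute with the other operators under the trace, and
\[v'v=\partial_xe_x,\qquad vv'=\partial_x(1-e_x).\]
So under the trace we may replace $\partial_R$ by $2^{|R|}\partial_Re_R$. Both variables are now new of level $(\fn,\fy)$. By Lemma \ref{lem:new}(2) we may insert the exchange of variables, which turns the partial trace into composition. Thus
\[\Xi(1)\,\cN^2\partial_Re_R=2^{|R|}\,\sigma(\cQ_1)\cQ_2\,\cN^2\partial_R\,\Pi_N^{\sigma,+}\,\theta e_R.\]
Since $\theta$ is invertible and $\sigma(\cQ_1)$ is another generic choice, the proposition follows.
\end{proof}

\section{Hecke functors and the eigensheaf}\label{sec:hecke}

A motive on a smooth stack is \emph{pure} if it is a summand of a finite sum of objects $p_*\mathbf 1_Z\{n\}$, with $Z$ smooth and $p$ proper of Deligne--Mumford type. Morphisms between pure motives are given by cycles on fibre products. Hence:
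\begin{itemize}
\item[(E)] A morphism of pure motives given on an open substack, on a generic fibre, or on a $\GL_n$-torsor comes from a morphism on the whole stack.
\end{itemize}

\subsection{Hecke functors}
Let $t:C\to\PP^1$ be unramified over $0,1,\infty,s_0$, not necessarily Galois. Put $\fn=t^{-1}\{0,1,\infty\}$ and $\fy=t^{-1}(s_0)$. The surface $\pi:E\to C$ of \eqref{eq:E} has fibres $I_2$ over $\fn$ and $I_0^*$ over $\fy$. The pure motive $\cV=(\pi_*\mathbf 1)^-$ has realization $V[-1]$, where $V=R^1\pi_*\overline\QQ_\ell$ is a middle extension with monodromy $\mathrm{SL}_2$. Its only cohomology is $H^1(C,V)$, of dimension
\[b=4g_C-4+|\fn|+2|\fy|.\]

Consider triples $(\cF,(\ell_c)_{c\in\fn},\Theta)$, where $\Theta$ is a square root of the line $\bigotimes_{y\in\fy}\det\cF_y$. Let $\bB$ be their stack modulo twisting by line bundles. Let $\tB$ be their stack modulo only scalars and twisting by $\cO(c_0)$, for a fixed $c_0\in\fn$. Each has two components, and $\rho:\tB\to\bB$ is a torsor under the Jacobian $J$ of $C$. We only consider motives on which $-1\in\mathrm{Aut}(\Theta)$ acts by $-1$. On $\bB$ they define functions of level $(\fn,\fy)$.

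Let $\Hk_n$ classify injections $f:\cG\to\cF$ of colength $n$ with $f(\ell_c)\subset\ell_c$, together with a map $\Theta_\cG\to\Theta_\cF$ whose square is $\prod_y\det f_y$. Both projections of $\Hk_1$ are smooth and proper. Their fibres are ruled surfaces, blown up at one point over each $c\in\fn$ and with a square root taken along $\fy$. We get functors
\[H:\DM(\bB)\to\DM(C\times\bB),\qquad \Av_n:\DM(\bB)\to\DM(C^{(n)}\times\bB)\]
from $\Hk_1$ and $\Hk_n$, and similarly on $\tB$. Both vanish over divisors meeting $\fy$. Away from these, $\Hk_n$ is smooth and the iterate of $\Hk_1$ is generically finite over it. So $\Av_n$ is a summand of $r_*H^n$, where $r:C^n\to C^{(n)}$. Generically it is the $\mathfrak S_n$-invariant part.

\begin{lemma}\label{lem:GJ}
The functor $R\Gamma(C^{(n)},\Av_n)$ is zero for $n>b$. For $n=b$ it acts on functions as $\LL^b\prod_{c\in\fn}w_c$.
\end{lemma}

\begin{proof}
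This is the argument of Godement and Jacquet. The kernel at $(\cG,\cF)$ is the compactly supported cohomology of $\prod_y\chi(\det f_y)$ on the vector space of parabolic maps $f:\cG\to\cF$. Let $\Sigma$ be the image of this space in $\bigoplus_y\Hom(\cG_y,\cF_y)$. By Serre duality, $\Sigma^\perp$ is the image of the space of parabolic maps
\[f':\cF\to\Big(\prod_cw_c^{-1}\Big)\cG\otimes\omega_C(\fy).\]
The target has degree $\deg\cF+b-n$.

If $n>b$, then $\det f'=0$ for all $f'$. Fix $y\in\fy$. The projection of $\Sigma^\perp$ to the factor at $y$ is isotropic for $\det$, so $\Sigma\cap\Hom(\cG_y,\cF_y)$ contains an isotropic plane. On each translate of this plane, $\det f_y$ is either zero or a nonconstant affine function. So the kernel vanishes.

If $n=b$, the injective $f'$ are the isomorphisms. The Fourier transform of $\chi\circ\det$ on $2\times2$ matrices is $\LL^2\chi\circ\det$. Poisson summation and Riemann--Roch give the stated formula.
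\end{proof}

\subsection{Rankin--Selberg functors}
We will work on products of the stacks $\bB$ of several such curves. A \emph{leg} over $C$ is either the functor $\cV\boxtimes-$, or the pullback of the Hecke functor of one factor along a map of curves over $\PP^1$.

Two legs $a,b$, applied at the same point of $C$, are given by a correspondence over $C$; for $\cV$ we use $E$ and take the anti-invariant part. After normalization over $\fy$, its only singularities are families of ordinary double points over $\fn$. Blow them up and split off the Tate summands carried by the exceptional quadrics. This gives a pure kernel whose realization is the intersection complex. Let $M_{ab}$ be the resulting functor, integrated over $C$ and twisted by $\{2\}$. It preserves purity and receives a map from $M_{ab}^c=R\Gamma_c(U,ab)\{2\}$.

\begin{proposition}\label{prop:X}
There is a shifted perverse sheaf $P$ on $\bB$, simple on each component, with the following properties.
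\begin{enumerate}
\item $H(P)\cong V[-1]\boxtimes P$, and commuting two Hecke functors permutes the factors of $V\boxtimes V$. Moreover $w_cP\cong P$, and $P$ is killed by integration over $\ell_c$.
\item There are integers $N_0,k$ and pure motives $\tX_N$ on $\tB$, for $N\ge N_0$, with realization $\bigoplus_{j=0}^{N-k}\rho^*P[2j]$. There are morphisms $\tX_{N+1}\to M_{\cV H}\tX_N\to\tX_{N+1}$ whose composite realizes to the identity.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: symmetric powers.} Put $M=M_{\cV H}$. The functor $M^N$ has a pure kernel $\cK_N$ on $\Hk_N$, pulled back from the finite type stack of the quotients $\cF/\cG$. Over a point outside $\fn$, the realization of $\cK_1$ is lisse on a projective line. Over $c\in\fn$ it is the kernel of monodromy on $\Psi V\otimes\cZ$. Here $\Psi V$ is the nearby fibre and $\cZ$ is Gaitsgory's central sheaf for the standard representation. Both logarithms of monodromy have square zero, and the first is nonzero. So a projection $\Psi V\to V_c$ identifies this kernel with $V_c\otimes\cZ$.

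By \cite{Ga}, the convolution $\cZ^{*n}$ is perverse and is the sheaf of nearby cycles attached to the $n$-th tensor power of the standard representation. Hence the realization of $\cK_N$ is perverse on all fibres over $C^{(N)}$, up to a common shift. Being self-dual, it is the intermediate extension from the generic fibre. So the generic symmetrizer, normalized to act on $V^{\boxtimes N}$ without signs, extends to an idempotent of the realization. Its image over $nc$ is $V_c^{\otimes n}$ times the central sheaf of $\Sym^n$.

By (E) this idempotent comes from an endomorphism of $\cK_N$. The geometric stalks of $\cK_N$ lie in the thick subcategory generated by twists of products of elliptic curves. Their minimal weight complexes have homologically trivial differentials. So, by Kimura's theorem, an endomorphism with zero realization is nilpotent on each stalk. By Noetherian induction it is nilpotent on a frame bundle of the stack. It is then nilpotent, because the kernel of this pullback is generated by Chern classes and $\Hom(\cK_N,\cK_N\{-j\})=0$ for $j\gg0$. Thus the idempotent lifts to $\DM$. It defines a summand $\Sym^NM$ of $M^N$.

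\emph{Step 2: trace functions.} To determine realizations on a given quasi-compact open set, we spread out and reduce to $\FF_q$. There, pure complexes are determined geometrically by their trace functions. By \cite{De}, $V$ corresponds to a cuspidal representation $\pi_V$. Let $f$ be its normalized newform.

By Step 1, $\Sym^NM$ acts on an automorphic representation $\pi'$ by $\pm q^{-2N}$ times the coefficient of $u^N$ in $L(u,\pi_V\times\pi')$. This $L$-function is a polynomial of bounded degree unless $\pi'$ is a twist of $\pi_V$ by a character of the degree. So for large $N$ the operator is a multiple of the projection onto $f$, on each component. Write
\[L(u,V\otimes V)=\frac{p(u)}{(1-qu)(1-q^2u)},\qquad \deg p=2k,\qquad \mu=\frac{p(q^{-2})}{1-q^{-1}}.\]
By the functional equation, the coefficient of $u^N$ is $\mu q^{2N}(1-q^{k-1-N})$. The Rankin--Selberg formula in squarefree level gives $\langle f,f\rangle=q^{\mathrm{const}}(q-1)\mu$ on each component of $\tB$. So for a motive $A_0$ on one component, the trace function of $\Sym^NM(A_0)$ is
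\begin{equation}\label{eq:trace}
\pm q^{\mathrm{const}}(1+q^{-1}+\dots+q^{k-N})\,\langle A_0,f\rangle\,f.
\end{equation}

We choose $A_0$ as follows. Consider the extensions $\cF_\xi$ of $\cO$ by $\omega_C(\fn)$ split along $\fn$ by the $\ell_c$, where $\xi\in\mathbb A^1$. The Fourier expansion gives $f(\cF_\xi)=\sum_{s\ne0}\chi(s)^{|\fy|}\psi(s\xi)$. It also shows that $f$ vanishes on bundles having a subbundle of larger degree transversal to the $\ell_c$. Take $\cG=\cF_0$ if $|\fy|$ is even and $\cG=\cF_1$ otherwise. A specialization of $\cG$ receives a nonzero map from $\omega_C(\fn)$. If it is not some $\cF_\xi$, saturate this map and apply $w_c$ wherever the image is $\ell_c$. This shows that $f$ vanishes at all proper specializations of $\cG$.

The automorphism group of $\cG$ in $\tB$ is $\mu_2\times(\mathbb G_a^{g_C}\rtimes\mathbb G_m)$ in the even case and $\mu_2\times\mathbb G_a^{g_C}$ in the odd case. By resolution of singularities, the sign representation of $\mu_2$ extends to a pure motive $A_0$ supported on the closure of $\cG$. Then $\langle A_0,f\rangle$ is, up to sign, a power of $q$, possibly times a Gauss sum. Put
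\[\tX_N=\Sym^NM(A_0\oplus w_{c_0}A_0).\]
The morphisms in (2) are the inclusion and projection between $\Sym^{N+1}M$ and $M\,\Sym^NM$.

\emph{Step 3: the sheaf $P$.} By \eqref{eq:trace} and purity, $H\tX_N$ and $V[-1]\boxtimes\tX_N$ have isomorphic realizations. So for a simple summand $P_1$ of the realization of $\tX_N$ we have $H^2(P_1)=(V\boxtimes V)[-2]\boxtimes P_2$ for some $P_2$. Exchanging the two Hecke functors acts by the permutation of $V\boxtimes V$ times an involution of $P_2$, with eigenspaces $P_2^\pm$. On the diagonal, the anti-invariant part of $H^2$ is $Z_x\{-1\}$. Hence $Z_xP_1\cong P_2^+\oplus(P_2^-)^{\oplus3}$. Thus $P_2^-=0$, and $Z_xP_1$ is independent of $x$. It follows that $P_2\cong P_1$.

So $P_1$ is one component of a Hecke eigensheaf for $V$. Its trace function is cuspidal, as $V$ is irreducible, and is proportional to $f$ by multiplicity one. Hence there is only one $P_1$ on each component. Subtracting consecutive cases of \eqref{eq:trace} shows that $f$ is the trace function of $P_1$ times that of a virtual Frobenius module $d$. Since $f(\cF_1)$ is $-1$ or a Gauss sum, $d$ is a unit. After enlarging $\FF_q$, it is therefore one-dimensional up to sign. Now \eqref{eq:trace} and purity give the multiplicities in (2). Descent along $\rho$ and the rest of (1) follow by purity from the corresponding properties of $f$.
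\end{proof}

We put $X_N=\rho_*\tX_N\{g_C\}$.

\section{Isotypic motives}\label{sec:iso}

From now on $\bB$ denotes a product of the stacks above, and $P$ the external product of their sheaves.

\begin{definition}
A pure motive $A$ on $\bB$ is \emph{isotypic} if, on each component, its realization is a finite sum of complexes $P[j]$ with $j\ge0$. Let $\rD(A)$ be the multiplicity space for $j=0$, summed over the components. Let $\cC$ be the idempotent completion of the category whose objects are the isotypic motives and whose morphisms are the linear maps $\rD(A)\to\rD(B)$ induced by morphisms of motives. Write $A\preceq B$ if some morphism is bijective on $\rD$, and $A\simeq B$ for isomorphism in $\cC$.
\end{definition}

By comparison with the Betti realization, the Hom spaces of $\cC$ are finite-dimensional. So $\cC$ is a Krull--Schmidt category. If $A\preceq B\preceq A$, then by Cayley--Hamilton every morphism $A\to B$ which is bijective on $\rD$ is invertible.

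For legs $a,b$, a morphism $aA\to bB$ over $C\times\bB$ acts on the top perverse cohomology as $\id_V\otimes u$, for some $u:\rD(A)\to\rD(B)$. We use $\preceq$ and $\simeq$ in this setting too, and also on $\tB$.

\subsection{Formal properties}

\begin{lemma}\label{lem:formal}
Let $A,B$ be isotypic and let $a,b,c$ be legs.
\begin{enumerate}
\item $M_{ab}A$ is isotypic, and $\rD(M_{ab}A)=\rD(A)$ functorially. The cone of $M^c_{ab}A\to M_{ab}A$ lies in the thick subcategory generated by isotypic motives with $\rD=0$.
\item On $\cC$, the functors $M_{ab}$ commute, are symmetric in $a,b$, and do not change if the legs are pulled back to a cover. Moreover $M_{aa}A\simeq A$.
\item We have $aA\preceq bM_{ab}A$. If $aA\preceq bB$, then $M_{ac}A\preceq M_{bc}B$.
\item We have $M_{ac}A\preceq M_{bc}M_{ab}A$ and $A\preceq M_{ab}^2A$. If $A\simeq M_{ab}^2A$, then $aA\simeq bM_{ab}A$, and the same holds for summands of $A$.
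\end{enumerate}
\end{lemma}

\begin{proof}
The realization of $M^c_{ab}A$ is $R\Gamma_c(U,V\otimes V)[2]\otimes A$, and $H^2_c(U,V\otimes V)$ is a line. A boundary point outside $\fn$ contributes a pure motive realizing to copies of $A[2]$. At $c\in\fn$, the Hecke correspondence is a union of two lines. Each contributes a pure motive with zero realization, and their intersection contributes $w_cA$. So the contribution of $c$ is built from motives with zero realization and Atkin--Lehner translates of $A\{1\}$ and $A\{2\}$. This proves (1).

The top cohomology can be computed with compact supports on any dense open set of the curves involved. So by (E) it suffices to construct morphisms generically. Commutativity, symmetry, pullback and trace give the first assertions of (2).

At a general point $x$, the composite $a_xa_x$ has the summand $\id\{-1\}$, which realizes to $\bigwedge^2V_x$. For a Hecke functor it comes from the line of chains $\cF(-x)\subset\cG\subset\cF$. Together with the Gysin map of $x$ and the trace on $C$, this gives $A\preceq M_{aa}A\preceq A$. It also gives
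\[a_xA\to b_xb_xa_xA\{1\}\to b_xM_{ab}A,\]
which is a nonzero multiple of the identity on $V_x\otimes\rD(A)$. For the rest of (3), apply $c$ and integrate.

The first assertion of (4) follows from (3), and the second is the case $c=a$. If $A\simeq M_{ab}^2A$, then $aA\preceq bM_{ab}A\preceq aM_{ab}^2A\simeq aA$. The map $A\to M_{ab}^2A$ is natural, so its invertibility passes to summands.
\end{proof}

By Proposition \ref{prop:X}, $X_{N+1}\simeq M_{\cV H}X_N$ on each factor. We also have
\begin{equation}\label{eq:inter}
\tX_N\preceq\rho^*X_N\preceq\tX_{N+2m}\qquad(m\ge g_C).
\end{equation}
Indeed, $\rho^*X_N$ is the integral over $J$ of the translates of $\tX_N$, and the first map is the Gysin map of the origin. On $\tB$, the proof above gives $R\Gamma(C,Z_xA)\{1\}\simeq M_{HH}A\preceq M_{\cV H}^2A$. Iterate this $m$ times, and use a multisection of the surjection $C^m\to J$.

\subsection{From identities to isomorphisms}
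Let $\mathcal T$ be the thick subcategory generated by the isotypic motives.

\begin{lemma}\label{lem:lead}
There is a homomorphism $\lambda:K_0(\mathcal T)\to K_0(\cC)$ with $\lambda(A)=[A]$ for isotypic $A$. If the function of $z\in K_0(\mathcal T)$ is killed by a product, possibly empty, of independent operators $\cQ$, then $\lambda(z)=0$.
\end{lemma}

\begin{proof}
Choose a variety $Y$ which is a $\GL_n$-torsor over a quasi-compact open substack meeting the support of $P$ in every component. By (E), pullback to $Y$ does not change $\cC$. The weight complex on $Y$ \cite{Bo} gives an exact functor $\mathcal T\to K^b(\cC)$, and hence $\lambda$.

By \cite{Bo}, $K_0(\DM(Y))$ is the split Grothendieck group of pure motives. Divide the category of pure motives by the morphisms which vanish on perverse cohomology. The Grothendieck group of the idempotent completion is free on the indecomposable objects, and $\lambda(z)$ records the coefficients of the isotypic ones with $\rD\ne0$. For a connected group $G$, multiplication by $[G]\LL^{-\dim G}$ does not change $\lambda$. So the denominators in $R(Y)$ are harmless. This settles the case of the empty product.

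In general, work over the field of definition $\kappa$ of the generic points $x_i$ in the operators $\cQ$. Expand their product as $\sum_\nu c_\nu(\LL)T_\nu$, where $T_\nu=\prod T_{\nu_ix_i}$. It is the square of a nonzero element with integer coefficients, so $c_0\ne0$ by orthogonality of characters. The functor $T_\nu$ tensors multiplicity spaces with $\bigotimes\Sym^{\nu_i}V_{x_i}$. The $x_i$ are pairwise independent, so by Goursat's lemma the Galois group of $\kappa$ is Zariski dense in $\prod\mathrm{SL}(V_{x_i})$. Hence different $\nu$ involve different indecomposables, and the image of $c_0(\LL)z$ vanishes. So $\lambda(z)=0$ over $\kappa$. An isomorphism over $\kappa$ specializes to one over $\CC$.
\end{proof}

\begin{proposition}\label{prop:per}
Let $A$ be isotypic.
\begin{enumerate}
\item Let $H,H'$ be the Hecke functors of two factors attached to the same curve. Then $M_{HH'}^NA\simeq M_{HH'}^{N+2}A$ for $N\ge N_1$, where $N_1$ does not depend on $A$.
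\item Let $H,H_0$ be the Hecke functors of two factors related by a cyclic cover of prime degree, with generator $\sigma$. For $n\gg0$, the motive $B=M_{HH_0}^{2n}M_{H,\sigma^*H}^{2n}A$ satisfies $B\simeq M_{HH_0}^2B$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:formal}(1), $(M^c_{ab})^NA\to M_{ab}^NA$ becomes an isomorphism in $K^b(\cC)$. The symmetric group acts trivially on the top cohomology. Hence $\lambda(\LL^{-2N}\Pi_NA)=[M_{HH'}^NA]$, and similarly for $\Pi^\phi$, $\Pi^\sigma$ and $\cL$. Now (1) follows from Proposition \ref{prop:RS}(1), applied to $(\cQ_1\otimes\cQ_2)A$, and Lemma \ref{lem:lead}.

For (2), apply Lemma \ref{lem:lead} to Proposition \ref{prop:BC}, after clearing denominators and dividing by the top power of $\LL$. The terms of $\cN$ containing $\partial_c$ contribute nothing, since $e_cA$ and $e_cw_cA$ come from pure motives with zero realization. Each $\cL_N^+$ contributes the factor $2$, since $M_{HH}\simeq\id$. Each $\partial_x$ with $x\in R$ contributes $1$, by \eqref{eq:partial}.

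Put $A'=M_{H,\sigma^*H}^NA\oplus M_{H,\sigma^*H}^{N+1}A$. We conclude that the $p$-th difference of the sequence $[M_{HH_0}^{2n}A']$ vanishes for large $n$. Its coordinates in the basis of indecomposables lie between $0$ and $\dim\rD(A')$. So the sequence is eventually constant. The assertion follows from Lemma \ref{lem:formal}(2) and (4).
\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{sec:key}

\subsection{Linking the solvable quotients}
Let $G$ be the Galois group of $t$. Let $G_i$ run over its solvable subgroups, with $G_1=\{1\}$, and put $C_i=C/G_i$. On each $C_i$, take for $S$ the preimage of the branch locus of $t$ and of $\{0,1,\infty,s_0\}$. Let $\bB$ be the product of the stacks of the $C_i$. View their Hecke functors $H_i$ as legs over $C$. Write $X_N$ and $\tX_N$ for the external products. Put $m=2g_C$ and fix $N\ge N_0+N_1+m$, with $N_0,N_1$ valid for all factors.

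For each pair $G_i\triangleleft G_j$ of prime index, apply to $X_N$ the functors of Proposition \ref{prop:per}(2). We get an isotypic motive $K$ with $K\simeq M_{H_iH_j}^2K$ for all these pairs. By Lemma \ref{lem:formal}, we have $A\preceq M_{ab}^2A\preceq M_{\cV a}^2M_{\cV b}^2A$ for any $A$. Also $M_{\cV,\sigma^*H_i}\simeq M_{\cV H_i}$, because $\sigma^*\cV=\cV$. Therefore
\begin{equation}\label{eq:sandwich}
X_N\preceq K\preceq X_{N'}\qquad\text{for some }N'\ge N\text{ with }N'\equiv N\bmod 2.
\end{equation}

Let $\oK$ be the sum of the images of $K$ under all squarefree monomials in these $M_{H_iH_j}$ and the Atkin--Lehner involutions. Each of these functors preserves the isomorphism class of $\oK$. Every $G_i$ is joined to $G_1$ by a chain of such pairs. So Lemma \ref{lem:formal}(4) gives
\begin{equation}\label{eq:link}
H_i\oK\simeq H_1\oK\qquad\text{for all }i.
\end{equation}

\subsection{Identifying the eigenvalue}

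\begin{proposition}\label{prop:eigen}
We have $H_1\oK\simeq\cV\boxtimes\oK$.
\end{proposition}

\begin{proof}
The norm to $\PP^1$ of a line bundle is a power of $\cO(\infty)$ times a constant line. So the line $\bigotimes_y\det\cF_y$, and hence $\bB$, does not depend on $s_0$. Replacing $s_0$ by $s$ generically twists both $H_i$ and $V$ by $\chi((t-s)/(t-s_0))$. The newform stays the same function on $\bB$, so $P$ does not change.

Take $s$ to be a variable, and put $\kappa=\CC(s)$ and
\[\eta=\chi\big((t-s_0)\,s(s-1)(s-t)\big).\]
Let $H_i^\eta$ be the Hecke functor for $s$, twisted by a constant character so that generically $H_i^\eta=H_i\otimes\eta$. Put $\cW_i=R\Gamma(C_i,H_i^\eta)\{1\}$. Then $\rD(\cW_iA)=W_i\otimes\rD(A)$. Here $W$ is the geometric $H^1$ of the middle extension of $V(1)\otimes\eta$ on $C$, and $W_i=W^{G_i}$.

The formula for $b$ on $\PP^1$ gives $\dim W^G=1$. The twist of \eqref{eq:E} by $\eta$ has a point with $x=s$. It is not torsion, as $s$ is transcendental over $\CC(t)$. So its class $\nu$ spans $W^G$.

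Work first over $\overline\kappa$, and put $D=\rD(\oK)$. A word $\mathbf w$ in the $\cW_i$ gives a tensor product $W_{\mathbf w}$ of the $W_i$, with $\rD(\mathbf w\oK)=W_{\mathbf w}\otimes D$. Call a linear map $\beta:W_{\mathbf w}\to W_{\mathbf w'}$ \emph{admissible} if $\beta\otimes u$ is a morphism of $\cC$ for some $u\in\GL(D)$. Call it \emph{strict} if one can take $u=1$. Permutations of letters are strict, by (E) and Proposition \ref{prop:X}(1). It follows that both classes are closed under composition and tensor product. Strict maps are also closed under linear combinations. We have three further examples.
\begin{itemize}
\item The inclusion $W_i\to W$ and the projection $W\to W_i$ are admissible. To see this, twist \eqref{eq:link} by $\eta$, extend by (E), and use pullback and trace along $C\to C_i$.
\item Each $g\in G$ acts strictly on $W$. Take $G_i=\langle g\rangle$. The leg $H_i$ is $g$-equivariant, and we transport this structure to $H_1$ by \eqref{eq:link}. The automorphism of $D$ occurring in \eqref{eq:link} cancels against its inverse.
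\item There are admissible maps in both directions between the trivial line and $\det W_i\subset W_i^{\otimes\dim W_i}$. Indeed, the summand of $\cW_i^{\dim W_i}\oK$ cut out by $\Av$ has multiplicity space $\det W_i\otimes D$. By Lemmas \ref{lem:GJ} and \ref{lem:lead}, it is isomorphic to an Atkin--Lehner translate of $\oK$, hence to $\oK$.
\end{itemize}

By Solomon's theorem \cite[Theorem 8.10]{Is}, the trivial character of $G$ is an integral combination of permutation characters induced from solvable subgroups. So there are lists of indices $I^\pm$ with
\[\QQ\oplus\bigoplus_{i\in I^-}\QQ[G/G_i]\cong\bigoplus_{i\in I^+}\QQ[G/G_i].\]
Hence $W^G\otimes\bigotimes_{I^-}\det W_i$ and $\bigotimes_{I^+}\det W_i$ are lines in the same power $W^{\otimes n}$, on which the centralizer of $G$ in $\GL(W)$ acts by the same character. By Schur--Weyl duality, elements of $\overline\QQ[G\wr\mathfrak S_n]$ carry each line onto the other, and these elements act strictly. Cancelling the determinants, we find that the inclusion of the line $W^G$ into $W$ and the projection onto it are admissible.

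So there is a morphism $\alpha:\oK\to\cW_1\oK$ inducing $\nu\otimes u$, with $u$ invertible. Since $\nu$ is Galois invariant, averaging makes $\alpha$ defined over $\kappa$.

The double cover of $U_\kappa$ with character $\eta$ is the generic fibre $\Gamma$ of the map $x:E|_U\to\PP^1$. Thus $\alpha$ gives a morphism $\mathbf 1\boxtimes\oK\to\pi^*H_1\oK\{1\}$ over a dense open subset of $\Gamma$. By (E) it extends over $E|_U$. By adjunction we obtain
\[\mathbf e:\cV\boxtimes\oK\to H_1\oK\]
over $U$, and then over $C$ by (E). It induces $\id_V\otimes u'$ for some $u'$. By construction, over a dense open subset of $U_\kappa$, the morphism $\alpha$ is the class of the point $x=s$ followed by $\mathbf e$. Restriction to such an open set is injective on $W$. So $\nu\otimes u'=\nu\otimes u$, and $u'$ is invertible.

This proves $\cV\boxtimes\oK\preceq H_1\oK$. The dual argument starts from the projection $W\to W^G$ and uses compact supports on the open sets. It gives the reverse relation.
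\end{proof}

\subsection{An eigenobject with even cohomology}
We now work on $\bB\times\bB$, with primes for the second factor. By \eqref{eq:link}, Proposition \ref{prop:eigen} and Lemma \ref{lem:formal}(3),
\[M_{H_iH_i'}(\oK\boxtimes A)\simeq\oK\boxtimes M_{\cV H_i}A\]
for every isotypic $A$. Proposition \ref{prop:per}(1) then gives $\oK\boxtimes X_n\simeq\oK\boxtimes X_{n+2}$ for $n\ge N_0+N_1$. The map induced by $X_n\preceq X_{n+2}$ is therefore invertible, so the same holds for the summand $K$.

Pull back to $\tB\times\tB$, omitting $\rho^*$. By \eqref{eq:inter} and \eqref{eq:sandwich},
\[Z:=\tX_N\boxtimes\tX_{N'+m}\ \preceq\ K\boxtimes X_{N'+m}\ \simeq\ K\boxtimes X_{N-m}\ \preceq\ \tX_{N'+m}\boxtimes\tX_N.\]
Exchanging the two factors shows that the last term is $\preceq Z$. So all four terms are isomorphic. In particular $Z$ is a summand, in $\cC$, of $L=\oK\boxtimes X_{N'+m}$, and $H_1L\simeq\cV\boxtimes L$. By Proposition \ref{prop:X}(2), the multiplicity spaces of $Z$ lie in even degrees only.

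\subsection{Return to rational equivalence}
Put $n=b+1$, and let $\Lambda$ be the alternating part of $r_*\cV^{\boxtimes n}$ on $C^{(n)}$. Then $R\Gamma(C^{(n)},\Lambda)=\bigwedge^nh(E)^-$. As $\cV$ realizes in odd degree, $\Lambda$ realizes to a shift of $(r_*V^{\boxtimes n})^{\mathfrak S_n}$. This is a simple perverse sheaf up to shift.

Lift the inclusion and projection of $Z$, and the isomorphism $H_1L\simeq\cV\boxtimes L$ and its inverse, to morphisms in $\DM$. Iterating the last two, we obtain
\[\Phi:\Lambda\boxtimes Z\to r_*H_1^nL\to\Av_nL\to r_*H_1^nL\to\Lambda\boxtimes Z.\]
By Lemma \ref{lem:GJ}, $R\Gamma(C^{(n)},\Phi)=0$ in $\DM$.

Fix a component of $\tB\times\tB$. On perverse cohomology, $\Phi$ acts through a graded endomorphism $u$ of the full multiplicity space of $Z$. By Proposition \ref{prop:X}(1), $u$ is invertible in degree $0$. All degrees are even, so some power $u^j$, $j\ge1$, has nonzero supertrace.

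Choose a complex point $z$ at which the stalk of $\rho^*P$ has nonzero Euler characteristic, for example a general point of its support. The motive $Z_z$ is dualizable. Let $\varphi\in\mathrm{End}(\Lambda)$ be the partial trace of $\Phi^j$ over $Z_z$. Then $R\Gamma(C^{(n)},\varphi)=0$, and $\varphi$ realizes to a nonzero scalar.

Each geometric stalk of $\Lambda$ is a shift of a summand of a product of elliptic curves. By Kimura's nilpotence theorem, $\varphi$ is invertible on each stalk, so it is invertible. Hence $R\Gamma(C^{(n)},\Lambda)=0$. This vanishing descends from $\overline\QQ$ to $\QQ$. \qed

\section{Proof of Theorem \ref{thm:main} and its consequences}\label{sec:end}

\subsection{Proof of Theorem \ref{thm:main}}
Finite-dimensionality passes along dominant rational maps of surfaces. Projective K3 surfaces are covered by curves of genus one \cite{MM}. By the classification, every surface not of general type is thus dominated by a product of curves or by a non-isotrivial elliptic surface. After base change, we may assume that our surface $X$ is the minimal model of $y^2=x(x-1)(x-t)$, where $t:C\to\PP^1$ is Galois and $t$ is a square in $\CC(C)$.

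For $(\gamma,s_0)\in\mathrm{PGL}_2\times\mathbb A^1$, consider the surface \eqref{eq:E} with $\gamma\circ t$ in place of $t$. Remove the fibres over $0,1,\infty,s_0$. These open surfaces form a smooth family. The member at $(1,0)$ is the complement in $X$ of its singular fibres. Put $n=4g_C-3+5\deg t$. By Theorem \ref{thm:key}, the self-correspondence
\[\zeta=\sum_{\tau\in\mathfrak S_n}\mathrm{sgn}(\tau)\,\tau\circ(1-[-1])^{\otimes n}\]
of the $n$-th power is rationally trivial on the general member. By specialization it is so on every member. Thus, on $X^{2n}$, the class $\zeta$ is a sum of cycles each having one coordinate in a singular fibre.

The involution $[-1]$ acts by $-1$ on the transcendental motive $t_2(X)$ of \cite{KMP}, because the quotient is ruled. So $\zeta$ induces a nonzero multiple of the identity of $\bigwedge^nt_2(X)$. The singular fibres are unions of rational curves. Hence this identity lies in the tensor ideal generated by the Gysin maps $h(\PP^1)(-1)\to t_2(X)$ and their transposes.

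Such a Gysin map consists of a divisor class, which is zero in $t_2(X)$, and a zero-cycle of degree zero. The latter is smash-nilpotent \cite{Vo}. Smash-nilpotent morphisms form a tensor ideal which contains no nonzero idempotent. So $\bigwedge^nt_2(X)=0$. The other summands of $h(X)$ come from curves, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:bloch}}
The motive $t_2(X)$ has Chow group $\CH_0(X)_{\hom}$, which is a $\QQ$-vector space. Its cohomology is the irreducible Hodge structure $T(X)_\QQ$. In (2), the endomorphism $m(\Gamma)$ of $t_2(X)$ is therefore homologically trivial, hence nilpotent. In (1), both ${}^t\Gamma\circ\Gamma$ and $\Gamma\circ{}^t\Gamma$ are invertible on transcendental cohomology. By (2) they are invertible on Chow groups. \qed

\subsection{Proof of Theorem \ref{thm:HK}}
By \cite[Theorem 0.1]{Bu}, the motive of such a moduli space is a summand of a sum of twists of powers of the K3 surface. This gives (1). By \cite{Yin}, statement (2) is equivalent to the finite-dimensionality of $h(X)$.

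For (3), let $\phi\ne\id$ be the automorphism. By \cite[\S\S4--5]{LYZ}, the variety is a Bridgeland moduli space on a twisted K3 surface $X$, and on an open set $\phi$ is induced by an (anti-)autoequivalence. So $c_2(\phi(F))=\alpha(c_2(F))$ for general $F$, where $\alpha$ is an affine map on the zero-cycles of the relevant degree. Its linear part is a correspondence acting trivially on $H^{2,0}(X)$. By Theorem \ref{thm:bloch}(2), $\alpha$ is unipotent. A periodic point of a unipotent affine map over $\QQ$ is fixed, so $c_2(\phi(F))=c_2(F)$. By the criterion of Marian and Zhao \cite{MZ}, in the twisted form given in \cite[\S4.2]{LYZ}, the points $\phi(F)$ and $F$ are rationally equivalent. \qed

\end{document}
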